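\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ly}{\langle y\rangle}
\newcommand{\fp}{\operatorname{f.p.}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Blowup analysis for the Casimir force]{Blowup analysis for the Casimir force between two nearly touching perfect conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Casimir force between two perfect conductors blows up when their distance $\eps$ tends to zero. We determine this blowup for conductors with $C^3$ boundaries, which need not be strictly convex and may have flat faces. By an energy method we prove a pointwise formula for the electromagnetic vacuum stress in the narrow region. It yields the proximity force approximation, together with the first correction predicted by the derivative expansion. For a nondegenerate contact point we also find the next term. It has relative order $\eps^{3/2}$, it is strictly positive, and its coefficient is given by the heat trace of an explicit Schr\"odinger operator in the plane.
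\end{abstract}

\maketitle

\section{Introduction and main results}

Two uncharged perfect conductors in vacuum exert a force on each other, produced by the ground state fluctuations of the electromagnetic field. For infinite parallel plates at distance $\eps$, Casimir \cite{cas} found the attraction $\pi^2/(240\eps^4)$ per unit area, in units with $\hbar=c=1$. Real bodies are bounded and curved. Measurements such as \cite{lam} are therefore interpreted through the proximity force approximation, which goes back to Derjaguin \cite{der}: one applies Casimir's formula with the local width of the gap and integrates. In this paper we prove this approximation for conductors of general shape, and we find the two terms that follow it.

The corrections have been studied extensively in the physics literature. For a sphere and a plane, Bordag and Nikolaev \cite{bn} obtained a first correction containing logarithms. Fosco, Lombardo and Mazzitelli \cite{flm} proposed to expand the energy in derivatives of the gap width. Assuming such an expansion, Bimonte, Emig, Jaffe and Kardar \cite{bejk} computed its first coefficient for the electromagnetic field and found no logarithms; see also Teo, Bordag and Nikolaev \cite{tbn}. These derivations are formal and give no bound for the remainder. A massless mode in the gap is known to threaten the locality of the expansion \cite{flm2}. Indeed, for a sphere and a plane a further term of relative order $\eps^{3/2}$ was detected numerically and discussed in \cite{him,hsmi}. On the mathematical side, Casimir energies and forces have been given a rigorous foundation by Hanisch, Strohmaier and Waters \cite{hsw}, Fang and Strohmaier \cite{fs}, Strohmaier \cite{str}, and Strohmaier and Waters \cite{sw}. We are not aware of a proof of the small distance asymptotics of the electromagnetic force for general shapes. Nor do we know of a formula, even a formal one, for the coefficient of the $\eps^{3/2}$ term in that generality.

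Our starting point is the perfect conductivity problem, where narrow regions are well understood; see \cite{kel,bly,llby} and the survey \cite{dy}. Ju, Li and Xu \cite{jlx} treated conductors with flat faces, and Dong and Xu \cite{dx} extended this to the $p$-Laplacian. The idea we take from \cite{jlx} is to carry the explicit solution of a flat gap to the true gap by means of the relative height, and to bound the energy of the remainder in terms of the local width alone. The shape of the contact then enters only through a final integral, and strict convexity is not needed. One part of their proof has no counterpart here. The field of a source between conducting plates decays only algebraically, so the energy iteration of \cite{llby,jlx} is not available. We use instead a M\"obius transformation of $\R^4$ which removes the slope of the gap. The slowly decaying field is the origin of the $\eps^{3/2}$ term.

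We now describe the setting. Write $x=(x',x_3)$ and $B'_R=\{|x'|<R\}$. Let $D_1^0,D_2\subset\R^3$ be disjoint open sets, with $D_1^0$ bounded. Assume that in the cylinder $B'_{2R_1}\times(-R_1,R_1)$ they are given by $x_3>h_1(x')$ and $x_3<h_2(x')$, where
\begin{equation}\label{h}
h_i\in C^3(\overline{B'_{2R_1}}),\qquad |h_i|\le R_1/2,\qquad h_1(0')=h_2(0')=0 .
\end{equation}
Assume also that their closures meet only in $B'_{R_1}\times(-R_1,R_1)$, and that
\begin{equation}\label{slope}
|\nabla h_1|^2+|\nabla h_2|^2\le\kappa_0\,(h_1-h_2)\qquad\text{in }B'_{R_1}.
\end{equation}
Condition \eqref{slope} holds whenever $h_1\ge0\ge h_2$, since a nonnegative $C^2$ function satisfies $|\nabla h|^2\le Ch$ in the interior. So it covers all convex pairs, with an arbitrary contact set $\Sigma'=\{h_1=h_2\}$. It also holds at a nondegenerate contact of nonconvex bodies, see \eqref{nondeg}. For small $\eps>0$ put
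\[
D_1=D_1^0+(0',\eps),\qquad \Omega=\R^3\setminus\overline{D_1\cup D_2},\qquad
\delta=\eps+h_1-h_2,\qquad \bar h=\tfrac12(h_1+h_2).
\]
Constants $C$, and those implied by $O(\cdot)$, may depend on $D_1^0$ and $D_2$ but not on $\eps$.

We use the standard definition of the force at zero temperature \cite{bm,dc,str}. Let $\curl_0$ be the closure in $L^2(\Omega)$ of the curl on $C_c^\infty(\Omega)$. Let $L_e=\curl_0^*\curl_0$ and $L_m=\curl_0\curl_0^*$, and let $L_0=\curl\curl$ in $\R^3$. The equal time correlations of the electric and magnetic fields are $\frac12L_e^{1/2}$ and $\frac12L_m^{1/2}$. The kernel of $\frac12(L_e^{1/2}+L_m^{1/2})-L_0^{1/2}$ is smooth in $\Omega\times\Omega$, and we denote its value on the diagonal by $\mathsf C(x)$. The renormalized Maxwell stress
\[
T=\mathsf C-\tfrac12(\tr\mathsf C)I
\]
is divergence free in $\Omega$. (Lemma \ref{lem_T} contains both facts.) The \emph{Casimir attraction} is
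\begin{equation}\label{force}
\mathcal F(\eps)=-e_3\cdot\int_{\mathscr S}T n\,dS ,
\end{equation}
where $\mathscr S\subset\Omega$ is any closed surface enclosing $D_1$ and no part of $D_2$, with outer normal $n$.

Our first result gives the traction on the middle surface of the gap.

\begin{theorem}\label{thm1}
Assume \eqref{h} and \eqref{slope}. For $x'\in B'_{R_1}$ let $x=(x',\eps/2+\bar h(x'))$ and $\nu=(-\nabla\bar h(x'),1)$. Then
\begin{equation}\label{main1}
|T(x)\nu-p(x')\nu|\le C\,\delta(x')^{-5/2},
\end{equation}
where
\[
p=\frac{\pi^2}{240\,\delta^4}\Big[1+2|\nabla\bar h|^2+\Big(\frac13+\frac{10}{\pi^2}\Big)|\nabla\delta|^2-\Big(\frac1{18}+\frac{20}{3\pi^2}\Big)\delta\,\Delta\delta\Big].
\]
\end{theorem}

Integration gives the force. Put
\begin{equation}\label{F2}
\mathcal F_2(\eps)=\frac{\pi^2}{240}\int_{B'_{R_1}}\frac{1+\beta|\nabla\delta|^2+2\nabla h_1\cdot\nabla h_2}{\delta^4}\,dx',\qquad \beta=\frac23-\frac{10}{\pi^2}.
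\end{equation}

\begin{theorem}\label{thm2}
Assume \eqref{h} and \eqref{slope}. Then
\[
|\mathcal F(\eps)-\mathcal F_2(\eps)|\le C\int_{B'_{R_1}}\delta^{-5/2}\,dx'.
\]
In particular, as $\eps\to0$,
\begin{equation}\label{pfa}
\mathcal F(\eps)=(1+o(1))\,\frac{\pi^2}{240}\int_{B'_{R_1}}\frac{dx'}{\delta^4},\qquad\text{and}\qquad \eps^4\mathcal F(\eps)\to\frac{\pi^2}{240}|\Sigma'|.
\end{equation}
\end{theorem}

\begin{remark}
The first relation in \eqref{pfa} is the proximity force approximation. It shows that the force is attractive at small distances. The second is Casimir's formula for bounded bodies with flat faces. The expression \eqref{F2} is the $\eps$-derivative of the energy predicted in \cite{bejk}, and the value of $\beta$ is theirs.
\end{remark}

Next we consider a nondegenerate contact:
\begin{equation}\label{nondeg}
\Sigma'=\{0'\},\qquad \nabla h_1(0')=\nabla h_2(0')=0,\qquad S:=\nabla^2(h_1-h_2)(0')>0 .
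\end{equation}
For $\xi\in\R^2$ define
\[
H(\xi)=1+\tfrac12\,\xi\cdot S\xi,\qquad V=H^{1/2}\Delta H^{-1/2}=\frac{3|S\xi|^2}{4H^2}-\frac{\tr S}{2H}.
\]
Let $E_t(\xi)$ be the diagonal value of the kernel of $e^{t(\Delta-V)}$ on $\R^2$, and set
\begin{equation}\label{Lambda}
\Theta(t)=\int_{\R^2}\Big(E_t(\xi)-\frac{1-tV(\xi)}{4\pi t}\Big)d\xi,\qquad
\Lambda(S)=\frac1{8\sqrt\pi}\int_0^\infty\frac{\Theta(t)}{t^{3/2}}\,dt .
\end{equation}

\begin{theorem}\label{thm3}
Assume \eqref{h} and \eqref{nondeg}. Then $0<\Lambda(S)<\infty$, and
\[
\mathcal F(\eps)=\mathcal F_2(\eps)+\Lambda(S)\,\eps^{-3/2}+o(\eps^{-3/2})\qquad\text{as }\eps\to0 .
\]
\end{theorem}

\begin{remark}\label{rem_balls}
(1) Under \eqref{nondeg} the error bound of Theorem \ref{thm2} has order $\eps^{-3/2}$. So that bound is attained at every nondegenerate contact.

(2) For two balls of radii $r_1$ and $r_2\le\infty$, with $1/R=1/r_1+1/r_2$, we obtain
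\[
\mathcal F=\frac{\pi^3R}{360\,\eps^3}\Big[1+\Big(\frac16-\frac{10}{\pi^2}-\frac{R}{2(r_1+r_2)}\Big)\frac\eps R+\frac{360\,\Lambda(I)}{\pi^3}\Big(\frac\eps R\Big)^{3/2}+o(\eps^{3/2})\Big].
\]

(3) We do not evaluate $\Lambda$ in closed form. Positive temperature and imperfect conductors are not treated.
\end{remark}

Section \ref{sec2} expresses $T$ through an energy in $\R^4$ and proves Theorem \ref{thm1}. Theorem \ref{thm2} and Remark \ref{rem_balls}(2) are derived in Section \ref{sec3}. In Section \ref{sec4} we compute the limit of the remainder and prove Theorem \ref{thm3}.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

We add a Euclidean time $\tau$ and write points of $\R^4$ as $X=(y,z)$, with $y=(\tau,x')\in\R^3$ and $z=x_3$. Let $\ly=(1+|y|^2)^{1/2}$. Vectors are identified with one-forms, $\iota$ is the interior product, and $dd^*+d^*d=-\Delta$. A two-form $\alpha$ has the norm $|\alpha|^2=\sum_{i<j}\alpha_{ij}^2$. It splits as $\alpha^\perp+\alpha^\parallel$, where $\alpha^\perp=e\wedge dz$ with $e\in\R^3$, and $\alpha^\parallel$ does not contain $dz$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2$.

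For an open set $M\subset\R^4$, let $\mathcal E(M)$ be the closure in $L^2(\R^4)$ of the forms $dA$, where $A$ is a smooth one-form with compact support in $M$. Let $P_M$ be the orthogonal projection onto $\mathcal E(M)$. By the Fourier transform, $\mathcal E(\R^4)$ consists of all closed $L^2$ two-forms. Hence $P_{\R^4}-P_M$ is the orthogonal projection onto
\[
\mathcal B(M)=\{F\in L^2(\R^4):\ dF=0\text{ in }\R^4,\ \ d^*F=0\text{ in }M\}.
\]
These forms are harmonic in $M$. With an orthonormal basis $(F_k)$ of $\mathcal B(M)$, define at $X\in M$ the quadratic form $K[\alpha]=\sum_k(F_k(X)\cdot\alpha)^2$ and the tensor
\begin{equation}\label{defT}
T_M(X)_{ij}=\sum_k\Big(\iota_iF_k\cdot\iota_jF_k-\tfrac12I_{ij}|F_k|^2\Big)(X).
\end{equation}
In terms of $K$ and its polarization,
\begin{equation}\label{Tzz}
(T_M)_{zz}=\frac12\sum_jK[dy_j\wedge dz]-\frac12\sum_{i<j}K[dy_i\wedge dy_j],\quad
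(T_M)_{zi}=\sum_jK(dy_j\wedge dz,dy_j\wedge dy_i).
\end{equation}
Let $\varphi$ be smooth and radial about $X$, with integral one and support in a ball contained in $M$. Put $J=\varphi\alpha$. The mean value property gives $F(X)\cdot\alpha=\langle F,J\rangle$ for $F\in\mathcal B(M)$. Therefore
\begin{equation}\label{KQ}
K[\alpha]=Q_{\R^4}-Q_M,\qquad Q_M:=\|P_MJ\|^2=\sup_{F\in\mathcal E(M)}\big(2\langle J,F\rangle-\|F\|^2\big).
\end{equation}
So the stress is determined by the energies $Q_M$ of six sources.

\subsection{Outline of the proof of Theorem \ref{thm1}}

We first collect the general properties of $T_M$.

\begin{lemma}\label{lem_T}
{\rm(i)} $T_M$ is smooth and divergence free, and $|T_M(X)|\le C\dist(X,\partial M)^{-4}$.

{\rm(ii)} If $M=\R\times\Omega$, then $T_M$ does not depend on $\tau$, and its spatial block is $T$.

{\rm(iii)} Let $\Phi$ be a M\"obius transformation and $\widetilde M=\{X\in\R^4:\Phi(X)\in M\}$. Then $\Phi^*$ is unitary on $L^2$ two-forms and maps $\mathcal E(M)$ onto $\mathcal E(\widetilde M)$. If $\Phi(0)=0\in M$ and $D\Phi(0)=\lambda O$ with $O$ orthogonal, then $T_{\widetilde M}(0)=\lambda^4O^{-1}T_M(0)O$.
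\end{lemma}

The next two formulas are classical \cite{bm,dk,dc}. We write $t_0=\pi^2/240$.

\begin{lemma}\label{lem_exact}
In a slab $\{|z|<l/2\}$ one has $(T_M)_{zz}=t_0l^{-4}$. In a wedge of angle $\pi/n$, $n\ge2$, at distance $r$ from the edge, the component of $T_M$ in the angular direction is
\[
(T_M)_{\vartheta\vartheta}=\frac{(n^2-1)(n^2+11)}{240\pi^2r^4}.
\]
\end{lemma}

Let $\kappa\ge1$, and let $c,\eta>0$ be small. We call $M$ an \emph{$\eta$-normal gap} with constant $\kappa$ if it contains the region
\[
\{|y|<c/\eta,\ \ -\tfrac12-g_-(y)<z<\tfrac12+g_+(y)\}
\]
and does not meet the two bounding graphs, where $g_\pm=q_\pm+l_\pm+r_\pm$ are $C^3$ functions such that
\begin{itemize}
\item $q_\pm$ is an even polynomial of degree at most $2$, with coefficients bounded by $\kappa\eta^2$;
\item $l_\pm$ is an odd polynomial of degree at most $3$, with coefficients bounded by $\kappa\eta^3$;
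\item $|r_\pm|+|\nabla r_\pm|\le\kappa\eta^4\ly^4$.
\end{itemize}
Nothing is assumed about the rest of $M$. We put $q=q_++q_-$. The main estimate is the following.

\begin{prop}\label{prop_normal}
There is an absolute constant $\gamma$ with the following property. Let $c$ be small in terms of $\kappa$, and let $\eta$ be small in terms of $\kappa$ and $c$. Then every $\eta$-normal gap satisfies
\[
T_M(0)e_z=t_0\big[1-4q(0)+\gamma\Delta q\big]e_z+O(\eta^3),
\]
with a constant depending only on $\kappa$ and $c$.
\end{prop}

A general gap has slopes of order $\eta$, and we remove them by a conformal map. Such maps have been used for Casimir problems of spheres in conformal field theory \cite{be}. Put $s_1=1$ and $s_2=-1$.

\begin{lemma}\label{lem_mob}
Suppose that in $\{|y|<1/\eta,\ |z|<3\}$ the set $M$ is given by $\zeta_2(y)<z<\zeta_1(y)$, where $\zeta_i\in C^3$ and
\[
\zeta_i=\frac{s_i}2+a_i\cdot y+\frac12\,y\cdot S_iy+\rho_i(y),
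\]
\[
|a_i|\le\kappa\eta,\qquad |S_i|\le\kappa\eta^2,\qquad |\rho_i|+|y||\nabla\rho_i|\le\kappa\eta^4|y|^3 .
\]
Let $a=a_1-a_2$ and $\bar a=(a_1+a_2)/2$. There is a M\"obius transformation $\Phi$ with $\Phi(0)=0$, such that $D\Phi(0)$ is a rotation taking $e_z$ to the direction of $(-\bar a,1)$. For all small $c$ and $\eta$ the set $\widetilde M$ is an $\eta$-normal gap, with a constant depending only on $\kappa$, and
\begin{equation}\label{qformula}
q(0)=-\tfrac12|\bar a|^2-\tfrac1{16}|a|^2,\qquad \Delta q=\tr(S_1-S_2)-\tfrac32|a|^2 .
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
In the situation of Lemma \ref{lem_mob}, put $\nu=(-\bar a,1)$. Proposition \ref{prop_normal} and Lemma \ref{lem_T}(iii) give
\begin{equation}\label{general}
T_M(0)\nu=t_0\Big[1+2|\bar a|^2+\Big(\frac14-\frac{3\gamma}2\Big)|a|^2+\gamma\tr(S_1-S_2)\Big]\nu+O(\eta^3).
\end{equation}
To find $\gamma$, take the wedge $\{2|z|<1+a\cdot y\}$ with $\eta=|a|=2\tan\frac\pi{2n}$. Here $r=1/|a|$ and $n|a|=\pi(1+|a|^2/12+O(|a|^4))$. Lemma \ref{lem_exact} gives
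\[
T_M(0)_{zz}=t_0\Big[1+\Big(\frac13+\frac{10}{\pi^2}\Big)|a|^2+O(|a|^4)\Big].
\]
Letting $n\to\infty$ and comparing with \eqref{general}, we obtain
\[
\frac14-\frac{3\gamma}2=\frac13+\frac{10}{\pi^2},\qquad \gamma=-\frac1{18}-\frac{20}{3\pi^2}.
\]

Now let $x$ be as in the theorem and $\delta=\delta(x')$. If $\delta$ exceeds a small fixed number, \eqref{main1} follows from Lemma \ref{lem_T}(i). Otherwise move $(0,x)$ to the origin and dilate $\R\times\Omega$ by $1/\delta$. By \eqref{h} and \eqref{slope}, the resulting set satisfies the hypotheses of Lemma \ref{lem_mob} with
\begin{equation}\label{params}
\eta=\sqrt\delta,\qquad a_i=\nabla h_i(x'),\qquad S_i=\delta\,\nabla^2h_i(x'),
\end{equation}
where the $\tau$-components are zero. The dilation multiplies the stress by $\delta^4$. Thus \eqref{general} is \eqref{main1}.
\end{proof}

\subsection{Proof of Lemmas \ref{lem_T} and \ref{lem_exact}}

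\begin{proof}[Proof of Lemma \ref{lem_T}]
(i) The mean value property and Bessel's inequality give $\sum_k|F_k(X)|^2\le C\dist(X,\partial M)^{-4}$. In the same way, the kernel $\sum_kF_k(X)\otimes F_k(X')$ of $P_{\R^4}-P_M$ converges locally uniformly in $M\times M$ with all derivatives. Each summand in \eqref{defT} is divergence free, because $dF_k=d^*F_k=0$ in $M$.

(ii) Independence of $\tau$ follows from translation invariance. Write two-forms as pairs $(\mathbf e,\mathbf b)$ of electric and magnetic parts, and take the Fourier transform in $\tau$. At a frequency $\omega\ne0$ the time component of $A$ can be removed by adding a gradient. So $\mathcal E(M)$ becomes the graph $\{(i\omega A,\curl_0A)\}$. The two diagonal blocks of the projection onto this graph are
\[
I-L_e(\omega^2+L_e)^{-1}\qquad\text{and}\qquad L_m(\omega^2+L_m)^{-1}.
\]
The same holds for $\R^4$ with $L_0$. Test $P_{\R^4}-P_M$ with $\theta(\tau)f(x)$, placed in the electric or the magnetic part, where $f\in C_c^\infty(\Omega)$ and $\theta$ is an approximate identity. For each of the three operators,
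\[
\frac1{2\pi}\int_\R\langle L(\omega^2+L)^{-1}f,f\rangle\,d\omega=\frac12\langle L^{1/2}f,f\rangle<\infty .
\]
By dominated convergence, the electric block of the kernel at equal times is the kernel of $\frac12(L_e^{1/2}-L_0^{1/2})$. The magnetic block is the kernel of $-\frac12(L_m^{1/2}-L_0^{1/2})$. Hence these kernels are smooth, and $\mathsf C=\sum_k(\mathbf e_k\otimes\mathbf e_k-\mathbf b_k\otimes\mathbf b_k)$. The spatial block of \eqref{defT} is $\mathsf C-\frac12(\tr\mathsf C)I$.

(iii) On two-forms in dimension four, a conformal map preserves the $L^2$ norm and commutes up to sign with the Hodge star. An $L^2$ two-form which is closed, or coclosed, away from one point is so across that point, because a cutoff at scale $\rho$ has a gradient of $L^2$ norm $O(\rho)$. Hence $\Phi^*$ maps $\mathcal E(\R^4)$ onto itself and $\mathcal B(M)$ onto $\mathcal B(\widetilde M)$. The assertions follow.
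\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_exact}]
We use images, as in \cite{bm}. Let $\mathcal G$ be the group generated by the reflections in the two faces, and put
\begin{equation}\label{images}
U=\sum_{g\in\mathcal G}\det(g)\,g^*\Big(\frac1{4\pi^2|\cdot|^2}*J\Big),\qquad A_0=d^*U,\qquad Z_0=dU .
\end{equation}
Then $J=dA_0+d^*Z_0$ in $M$, and the pullback of $A_0$ to each face vanishes. In the wedge, $A_0=O(|X|^{-3})$, and $A_0$ vanishes on the edge. In the slab $\Pi=\{|z|<\frac12\}$, Poisson summation gives
\begin{equation}\label{far}
U=\frac{\alpha^\perp}{4\pi|y|}+O(e^{-|y|})\qquad\text{for large }|y|,
\end{equation}
for a source centered on $\{y=0\}$, and this may be differentiated.

We cut $A_0$ off at infinity and in a layer of width $s$ along the faces. In the layer the tangential part of $A_0$ is $O(s)$, so the second cutoff changes $dA_0$ by $O(s^{1/2})$ in $L^2$. This shows that $dA_0$, restricted to $M$, belongs to $\mathcal E(M)$. Since $d^*Z_0$ is orthogonal to $\mathcal E(M)$, we have $P_MJ=dA_0$ in $M$.

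Let $\varrho_v$ be the reflection reversing the vector $v$. Differentiating twice, we find
\[
dd^*\frac{\alpha}{4\pi^2|v|^2}=\frac{\varrho_v^*\alpha}{\pi^2|v|^4}\qquad(v\neq0).
\]
By \eqref{KQ} and the mean value property, with $g'$ the linear part of $g$,
\[
K[\alpha]=-\sum_{g\ne1}\frac{\det g}{\pi^2|gX-X|^4}\;\alpha\cdot(\varrho_{gX-X}\,g')^*\alpha .
\]
If $g$ is a reflection, then $\varrho_{gX-X}\,g'=I$, and the term does not contribute to \eqref{Tzz}. If $g$ is a translation or a rotation, then $\varrho_{gX-X}\,g'$ is the reflection reversing $e_z$, respectively the angular direction. The term then contributes $3\pi^{-2}|gX-X|^{-4}$ to the component in question. The lemma follows from
\[
\sum_{k\ne0}(2k)^{-4}=\frac{\pi^4}{720},\qquad \sum_{k=1}^{n-1}\sin^{-4}\frac{\pi k}n=\frac{(n^2-1)(n^2+11)}{45}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop_normal}}\label{sub_normal}

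Fix $\varphi$ supported in $\{|X|<\frac18\}$, and let $|\alpha|=1$. Let $A_0,Z_0$ be the forms \eqref{images} of the slab $\Pi$, and $F_0=dA_0$. By \eqref{far},
\begin{equation}\label{decay}
|A_0|+|Z_0|\le C\ly^{-2},\qquad |F_0|\le C\ly^{-3},
\end{equation}
and all three forms decay exponentially if $\alpha=\alpha^\parallel$.

\medskip
\noindent{\bf STEP 1.} The auxiliary field. Fix a smooth radial function $\theta(X)$, equal to $0$ for $|X|\le\frac18$ and to $1$ for $|X|\ge\frac14$. Put
\[
v[g]=\theta\,\big[(\tfrac12+z)g_+-(\tfrac12-z)g_-\big],\qquad \Psi(y,z)=(y,z+v[g]).
\]
We have $|\nabla v[g]|\le C\eta^2\ly^2$, which is small for $|y|<c/\eta$. So $\Psi$ maps $\Pi\cap\{|y|<c/\eta\}$ diffeomorphically onto the gap. It is the identity on the support of $J$, and it preserves the relative height for $|X|\ge\frac14$. Define the symmetric matrix $\sigma$ by
\[
\int_{\rm gap}|F|^2=\int\sigma\,\Psi^*F\cdot\Psi^*F .
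\]
It is a smooth function of $\nabla v[g]$ and equals $I$ when $\nabla v[g]=0$. Let $m_q$ and $m_l$ be the differential of this function at $0$, applied to $\nabla v[q]$ and $\nabla v[l]$. They are defined in all of $\Pi$, and
\begin{equation}\label{m}
|m_q|\le C\eta^2\ly^2,\qquad |m_l|\le C\eta^3\ly^3,\qquad |\sigma-I-m_q-m_l|\le C\eta^4\ly^4,
\end{equation}
the last for $|y|<c/\eta$.

Let $\chi_0$ be a radial cutoff on $\R^3$, equal to $1$ for $|Y|\le c/3$ and to $0$ for $|Y|\ge c/2$. Put $\chi=\chi_0(\eta y)$ and $F_\chi=d(\chi A_0)$. The approximation used in the proof of Lemma \ref{lem_exact} is carried over by $\Psi$. Hence $(\Psi^{-1})^*F_\chi\in\mathcal E(M)$. This is our auxiliary field.

\medskip
\noindent{\bf STEP 2.} The energy of the remainder. In \eqref{KQ} replace $F$ by $(\Psi^{-1})^*F_\chi+F$. If $A$ is smooth with compact support in $M$, then $\Psi^*A$ vanishes near the faces of $\Pi$ over the support of $\chi$. So $\langle d^*(\chi Z_0),\Psi^*dA\rangle=0$. Since $\langle J,F_\chi\rangle=Q_\Pi$, we obtain
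\begin{equation}\label{split}
Q_M=2Q_\Pi-\langle\sigma F_\chi,F_\chi\rangle+\mathcal N,\qquad
\mathcal N=\sup_{F\in\mathcal E(M)}\big(2\langle\mathcal R,\Psi^*F\rangle-\|F\|^2\big),
\end{equation}
where
\begin{equation}\label{res}
\mathcal R=J-d^*(\chi Z_0)-\sigma F_\chi=\iota_{\nabla\chi}Z_0-d\chi\wedge A_0-(\sigma-I)F_\chi .
\end{equation}
This form is supported in $\{|y|\le c/(2\eta)\}$. By \eqref{decay} and \eqref{m},
\begin{equation}\label{resbound}
|\mathcal R|\le C\eta^2\ly^{-1},\qquad 0\le\mathcal N\le C\|\mathcal R\|^2\le C\eta^3 .
\end{equation}

\noindent{\bf STEP 3.} The energy of the auxiliary field. Put
\[
\mathcal I=\sigma F_\chi\cdot F_\chi-(I+m_q)F_0\cdot F_0-m_lF_\chi\cdot F_\chi .
\]
Where $\chi=1$ we have $|\mathcal I|\le C\eta^4\ly^{-2}$ by \eqref{m}. Elsewhere $|\mathcal I|\le C\eta^2|y|^{-4}$. With $Y=\eta y$, this says
\begin{equation}\label{Ibound}
|\mathcal I|\le C\eta^6\min\{|Y|^{-2},|Y|^{-4}\},\qquad\text{so}\qquad \int_\Pi|\mathcal I|\le C\eta^3 .
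\end{equation}
Since $\|F_0\|^2=Q_\Pi$, identity \eqref{split} becomes
\begin{equation}\label{exact}
Q_M=Q_\Pi-\int_\Pi m_qF_0\cdot F_0-\int_\Pi m_lF_\chi\cdot F_\chi+\Big(\mathcal N-\int_\Pi\mathcal I\Big).
\end{equation}

\noindent{\bf STEP 4.} Symmetry. The whole construction is equivariant under $O(3)$ acting on $y$, and under $z\mapsto-z$. The map $y\mapsto-y$ fixes $q_\pm$ and $\alpha^\parallel$, and reverses $l_\pm$ and $\alpha^\perp$. Therefore the $m_l$ term in \eqref{exact} vanishes when $\alpha=\alpha^\perp$ or $\alpha=\alpha^\parallel$. Its mixed part contains an exponentially decaying field and is $O(\eta^3)$. The mixed parts of $Q_{\R^4}$, of $Q_\Pi$ and of the $m_q$ term vanish. By \eqref{Tzz}, $T_M(0)_{zi}=O(\eta^3)$.

The contribution of the $m_q$ term to $T_M(0)_{zz}$ is a fixed linear function of $(q_+,q_-)$. It is invariant under $O(3)$ and under exchange of the two polynomials. So it equals $t_0(\gamma_0q(0)+\gamma\Delta q)$, with absolute constants $\gamma_0$ and $\gamma$. Thus
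\begin{equation}\label{Tzzexact}
T_M(0)_{zz}=t_0\big[1+\gamma_0q(0)+\gamma\Delta q\big]-\frac12\Big(\sum_{\alpha=dy_j\wedge dz}-\sum_{\alpha=dy_i\wedge dy_j,\ i<j}\Big)\Big(\mathcal N-\int_\Pi\mathcal I\Big),
\end{equation}
and the last term is $O(\eta^3)$. For the slab of width $1+2\eta^2$, Lemma \ref{lem_exact} shows that $\gamma_0=-4$. This proves Proposition \ref{prop_normal}.\qed

\subsection{Proof of Lemma \ref{lem_mob}}\label{sub_mob}

Let $\lambda=(1+|\bar a|^2)^{-1/2}$, and let $\Phi=O\circ\Phi_0$, where
\[
\Phi_0(X)=\frac{X-\frac12a|X|^2}{N},\qquad N=1-a\cdot y+\tfrac14|a|^2|X|^2,
\]
\[
O(y,z)=\Big(y-\frac{\lambda^2}{1+\lambda}(\bar a\cdot y)\bar a-\lambda z\bar a,\ \ \lambda(z+\bar a\cdot y)\Big).
\]
Then $\Phi_0$ is a M\"obius transformation with $\Phi_0(0)=0$ and $D\Phi_0(0)=I$, and $O$ is the required rotation.

Put $Y=\eta y$, $a_i=\eta\mathsf a_i$ and $S_i=\eta^2\mathsf S_i$, and define $\mathsf a,\bar{\mathsf a}$ accordingly. Write $\Phi=(\Phi_y,\Phi_z)$. The formulas show that $(\eta\Phi_y,\Phi_z)$ is a smooth function of $(Y,z,\eta^2)$ and of the bounded parameters $\mathsf a_i$, for $|Y|\le c$ and $|z|\le1$. At $\eta=0$ it equals
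\begin{equation}\label{mu}
\Big(\mu(Y),\ \frac z{N_0(Y)}+\bar{\mathsf a}\cdot\mu(Y)\Big),\qquad
\mu=\frac{Y-\frac12\mathsf a|Y|^2}{N_0},\quad N_0=1-\mathsf a\cdot Y+\tfrac14|\mathsf a|^2|Y|^2 .
\end{equation}

First suppose that $\rho_i=0$. The function $\Phi_z-\zeta_i(\Phi_y)$ is then smooth in $(Y,z,\eta^2)$, and its $z$-derivative is at least $\frac12$ for small $c$ and $\eta$. Its zero set is a graph $s_iz=\frac12+G_i(Y,\eta^2)$, where $G_i$ is smooth, uniformly in the parameters. Give $Y$ the weight $1$ and $\eta^2$ the weight $2$. Multiplying the equation $\Phi_z=\zeta_i(\Phi_y)$ by $N$, we find, up to terms of weight at least $3$,
\[
z\Big(1-\frac{|\bar a|^2}2+a_i\cdot\bar a\Big)=\frac{s_i}2\Big(N+a\cdot y-\frac{|a|^2|X|^2}2\Big)+\frac{y\cdot S_iy}2
=\frac{s_i}2\Big(1-\frac{|a|^2|X|^2}4\Big)+\frac{y\cdot S_iy}2 .
\]
So the Taylor expansion of $G_i$ has no terms of weight $0$ or $1$, and its part of weight $2$ is
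\[
\frac{|\bar a|^2}4-\frac{a_i\cdot\bar a}2-\frac{|a|^2}{32}-\frac{|a|^2|y|^2}8+\frac{s_i}2\,y\cdot S_iy .
\]
These are $q_+$ for $i=1$ and $q_-$ for $i=2$. Adding them gives \eqref{qformula}. The part of weight $3$ is an odd polynomial in $y$ with coefficients $O(\eta^3)$. The Taylor remainder and its $y$-gradient are $O(\eta^4\ly^4)$.

A nonzero $\rho_i$ changes the defining function, and its gradient in $(y,z)$, by $O(\eta^4\ly^3)$. The unperturbed function has bounded first and second derivatives. So the graph and its gradient also change by $O(\eta^4\ly^3)$. This proves the lemma.\qed

\section{Proof of Theorem \ref{thm2}}\label{sec3}

Choose $\mathscr S$ to contain the middle surface over $B'_{R_1}$, and to keep a fixed distance from both conductors elsewhere. On the middle surface $n\,dS=-\nu\,dx'$. By Lemma \ref{lem_T}(i) the rest of $\mathscr S$ contributes $O(1)$ to \eqref{force}. Hence
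\[
\mathcal F=\int_{B'_{R_1}}e_3\cdot T\nu\,dx'+O(1).
\]
We have $2|\nabla\bar h|^2=2\nabla h_1\cdot\nabla h_2+\frac12|\nabla\delta|^2$, and
\[
\int_{B'_{R_1}}\delta^{-3}\Delta\delta=3\int_{B'_{R_1}}\delta^{-4}|\nabla\delta|^2+O(1).
\]
Since $\frac12+(\frac13+\frac{10}{\pi^2})-3(\frac1{18}+\frac{20}{3\pi^2})=\beta$, it follows that $\int p=\mathcal F_2+O(1)$. Thus
\begin{equation}\label{FminusF2}
\mathcal F-\mathcal F_2=\int_{B'_{R_1}}(e_3\cdot T\nu-p)\,dx'+O(1),
\end{equation}
and the first assertion follows from Theorem \ref{thm1}.

By \eqref{slope}, $\mathcal F=t_0\int\delta^{-4}+O(\int\delta^{-3})$. Moreover $\int\delta^{-3}\le s\int\delta^{-4}+Cs^{-3}$ for every $s>0$, and $\int\delta^{-4}\to\infty$ because $\delta\le\eps+C|x'|^2$. This gives the first relation in \eqref{pfa}. The second follows by dominated convergence.\qed

\medskip
For two balls, use $s=h_1-h_2$ as the radial variable. Up to relative errors $O(s^2)$ in the first formula and $O(s)$ in the other two,
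\[
dx'=2\pi R\big(1-R^2(r_1^{-3}+r_2^{-3})s\big)ds,\qquad |\nabla\delta|^2=\frac{2s}R,\qquad 2\nabla h_1\cdot\nabla h_2=-\frac{4s}{r_1+r_2}.
\]
Also $R^2(r_1^{-3}+r_2^{-3})=\frac1R-\frac3{r_1+r_2}$. Therefore
\[
\mathcal F_2=\frac{\pi^3R}{360\,\eps^3}\Big[1+\frac\eps2\Big(\frac{2\beta-1}R-\frac1{r_1+r_2}\Big)+O(\eps^2)\Big].
\]
By scaling, $\Lambda(I/R)=R^{-1/2}\Lambda(I)$. So Remark \ref{rem_balls}(2) follows from Theorem \ref{thm3}.

\section{Proof of Theorem \ref{thm3}}\label{sec4}

Put $w=1/H$ and $L=-w^{-1}\dv(w\nabla\,\cdot\,)$, acting in $L^2(\R^2,w\,d\xi)$. Multiplication by $\sqrt w$ turns $L$ into $-\Delta+V$. Let $k_t(\xi,\xi')$ be the kernel of $e^{-tL}$ with respect to $w\,d\xi$, so that $E_t(\xi)=w(\xi)k_t(\xi,\xi)$. Put $\widetilde E_t=E_t-1/(4\pi t)$.

\subsection{Outline of the proof of Theorem \ref{thm3}}

We begin with some properties of $k_t$. Let $W_s$, $0\le s\le1$, be the planar Brownian bridge with covariance $2s(1-s)I$. The Feynman--Kac formula \cite{sim} reads
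\begin{equation}\label{FK}
k_t(\xi,\xi')=\frac{e^{-|\xi-\xi'|^2/4t}}{4\pi t\sqrt{w(\xi)w(\xi')}}\ \mathbb E\exp\Big(-t\int_0^1V\big(\xi+s(\xi'-\xi)+\sqrt t\,W_s\big)ds\Big).
\end{equation}
All derivatives of $V$ are bounded, and the expectation is even in $\sqrt t$. So it is smooth up to $t=0$, with bounded derivatives for $t\le1$. In particular $\widetilde E_t$ and its $\xi$-derivatives are bounded for $t\le1$.

Let $t\ge1$ and $u=e^{-tL/2}f$, where $f$ has norm one. In the weighted norm, the spectral theorem gives $\|\nabla u\|\le Ct^{-1/2}$ and $\|L^ju\|\le C_jt^{-j}$. We apply interior estimates on unit discs, where $w$ is comparable to a constant and the coefficients of $L$ are uniformly smooth. They give $w|u|^2\le C$, $w|\nabla u|^2\le C/t$ and $w|Lu|^2\le C/t^2$. By duality and the semigroup property,
\begin{equation}\label{large}
E_t\le C,\qquad |\partial_tE_t|+w\,\nabla\!\cdot\!\nabla'k_t(\xi,\xi)\le C/t\qquad(t\ge1),
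\end{equation}
where $\nabla'$ acts on the second variable. Applying $L$ to $k_t(\xi,\xi)$ and using the heat equation in each variable, we also get
\begin{equation}\label{ward}
\nabla\!\cdot\!\nabla'k_t(\xi,\xi)=-\tfrac12L(E_t/w)-\partial_tE_t/w .
\end{equation}
Since $L(1/w)$ is bounded, it follows that
\begin{equation}\label{Lbound}
|L(\widetilde E_t/w)|\le\frac C{t\,w}\qquad(t\ge1).
\end{equation}
Hence the integral
\[
\mathcal D(\xi)=\int_0^\infty(4\pi t)^{-1/2}L(\widetilde E_t/w)(\xi)\,dt
\]
converges absolutely and locally uniformly. It describes the remainder in Theorem \ref{thm1}.

\begin{prop}\label{prop_limit}
For fixed $\xi\in\R^2$ and $x'=\sqrt\eps\,\xi$,
\[
\lim_{\eps\to0}\eps^{5/2}(e_3\cdot T\nu-p)=\tfrac14w(\xi)^2\mathcal D(\xi).
\]
\end{prop}

\begin{lemma}\label{lem_int}
We have $0<\Lambda(S)<\infty$ and $\frac14\int_{\R^2}w^2\mathcal D\,d\xi=\Lambda(S)$.
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
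Substitute $x'=\sqrt\eps\,\xi$ in \eqref{FminusF2}. By Theorem \ref{thm1} and \eqref{nondeg},
\begin{equation}\label{dom}
\eps^{5/2}|e_3\cdot T\nu-p|\le C(1+|\xi|^2)^{-5/2}.
\end{equation}
The theorem follows from Proposition \ref{prop_limit}, dominated convergence and Lemma \ref{lem_int}.
\end{proof}

\subsection{Proof of Proposition \ref{prop_limit}}

Let $M$ be the set $\R\times\Omega$, centered at $(0,x)$ and dilated by $1/\delta(x')$. We use Lemma \ref{lem_mob} with $a_i,S_i$ as in \eqref{params}, but now with $\eta=\delta(x')/\sqrt\eps$. For fixed $\xi$ this is comparable to $\sqrt\delta$. Constants may now depend on $\xi$.

The parameters $\mathsf a_i,\mathsf S_i$ converge as $\eps\to0$, and $\mu,N_0$ denote the maps \eqref{mu} for the limit values. In the variable $Y=\eta y=(Y_0,Y')$, the width of $M$ converges locally uniformly to $\mathsf h(Y)=H(\xi+Y')/H(\xi)$. By \eqref{mu}, the width of $\widetilde M$ converges to $N_0\,(\mathsf h\circ\mu)$ for $|Y|\le c$. Put
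\[
\mathsf w=\frac1{\mathsf h},\qquad \widetilde{\mathsf w}=\frac1{N_0\,(\mathsf h\circ\mu)}=1+O(|Y|^2).
\]
The map $\mu$ is conformal with factor $1/N_0$, and $|\mu|^2=|Y|^2/N_0$. In particular
\begin{equation}\label{conf}
\int_{\mu(B)}\mathsf w\,\nabla\psi\cdot\nabla\psi'=\int_B\widetilde{\mathsf w}\,\nabla(\psi\circ\mu)\cdot\nabla(\psi'\circ\mu)\qquad\text{for }B\subset\{|Y|\le c\}.
\end{equation}

We apply Subsection \ref{sub_normal} to $\widetilde M$. Since $|\bar a|\le C\eta$ and $T_{\widetilde M}(0)_{zi}=O(\eta^3)$, we have $\delta^4e_3\cdot T\nu=T_{\widetilde M}(0)_{zz}+O(\eta^4)$. The first term in \eqref{Tzzexact} is exactly $\delta^4p$. For $\alpha=\alpha^\parallel$, exponential decay makes $\mathcal N$ and $\int\mathcal I$ of order $\eta^4$. So it remains to find the limit of $\eta^{-3}(\mathcal N-\int\mathcal I)$ for $\alpha=e\wedge dz$.

We write $\fp$ for the constant term of an asymptotic expansion in powers of $\rho\to0$, and $\fp\int_0^\infty$ for $\fp\int_\rho^\infty$. Put
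\[
\phi_0=d^*\frac e{4\pi|Y|}=\frac{e\cdot Y}{4\pi|Y|^3},\qquad b_0=d\,\frac e{4\pi|Y|},\qquad \phi_a=\chi_0\phi_0 .
\]

\noindent{\bf STEP 1.} The limit of the explicit part. The following limits hold locally uniformly for $Y\ne0$. By \eqref{far}, $\eta^{-3}F_0\to d\phi_0\wedge dz$ and $\eta^{-3}F_\chi\to d\phi_a\wedge dz$. The slopes of $g_\pm$ tend to zero, so the limit of $\sigma$ acts as $\widetilde{\mathsf w}$ on forms containing $dz$. On such forms $m_q$ and $m_l$ converge to homogeneous polynomials $p_2$ and $p_3$ in $Y$, of degrees $2$ and $3$. By \eqref{Ibound} and dominated convergence,
\[
\eta^{-3}\int_\Pi\mathcal I\to\int_{\R^3}\Big(\widetilde{\mathsf w}|\nabla\phi_a|^2-(1+p_2)|\nabla\phi_0|^2-p_3|\nabla\phi_a|^2\Big).
\]
Over $\{|Y|>\rho\}$, the second term integrates to a combination of $\rho^{-3}$ and $\rho^{-1}$, and the third term integrates to zero. Hence
\begin{equation}\label{limI}
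\eta^{-3}\int_\Pi\mathcal I\to\fp\int_{|Y|>\rho}\widetilde{\mathsf w}|\nabla\phi_a|^2 .
\end{equation}

\noindent{\bf STEP 2.} The limit of $\mathcal N$. Let $\mathcal X$ be the space of $\psi\in H^1_{\rm loc}(\R^3)$, modulo constants, with $\int\mathsf w|\nabla\psi|^2<\infty$. Then $C_c^\infty(\R^3)$ is dense in $\mathcal X$. Indeed, $\mathsf w$ does not depend on $Y_0$, so we may approximate $\nabla\psi$ by restricting its frequencies in $Y_0$ to $1/n<|\omega|<n$. The resulting field is the gradient of a function in $L^2(\mathsf w\,dY)$, which can be cut off and mollified.

By \eqref{res} and \eqref{far}, $\eta^{-3}\mathcal R\to f\wedge dz$ locally uniformly for $Y\ne0$, where
\begin{equation}\label{f}
f=\iota_{\nabla\chi_0}b_0-d\chi_0\,\phi_0-(\widetilde{\mathsf w}-1)d\phi_a=e\,\boldsymbol\delta-d^*(\chi_0b_0)-\widetilde{\mathsf w}\,d\phi_a .
\end{equation}
Here $\boldsymbol\delta$ is the Dirac mass at the origin. The second equality holds in distributions, since $e\,\boldsymbol\delta=d\phi_0+d^*b_0$ and $\widetilde{\mathsf w}-1=O(|Y|^2)$. By \eqref{resbound}, $\eta^{-3}|\mathcal R|\le C/|Y|$, which is square integrable near the origin.

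Define $\mathcal R'$ and $f'$ by
\[
\langle\mathcal R',F\rangle=\langle\mathcal R,\Psi^*\Phi^*F\rangle,\qquad \int f'\cdot\theta=\int f\cdot\mu^*\theta
\]
for all two-forms $F$ and all one-forms $\theta$ on $\R^3$. By Lemma \ref{lem_T}(iii), $\mathcal N=\|P_M\mathcal R'\|^2$. The maps $\Phi\circ\Psi$ are uniformly bi-Lipschitz. By Subsection \ref{sub_mob}, their Jacobian matrices in $(y,z)$ converge to the block diagonal matrix with blocks $D\mu$ and $\mathsf h\circ\mu$, locally uniformly for $Y\neq0$. The chain rule and dominated convergence give
\[
\|\mathcal R'-\mathcal R''\|^2=o(\eta^3),
\]
where $\mathcal R''=\eta^3f'(\eta y)\wedge dz$ in the gap of $M$ and $\mathcal R''=0$ elsewhere. Therefore $\mathcal N=\|P_M\mathcal R''\|^2+o(\eta^3)$. We claim that
\begin{equation}\label{limN}
\eta^{-3}\mathcal N\to\max_{\psi\in\mathcal X}\Big(2\int f'\cdot\nabla\psi-\int\mathsf w|\nabla\psi|^2\Big)=\int\mathsf w|\nabla\psi_*|^2,
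\end{equation}
where $\psi_*$ is the maximizer.

For the lower bound, let $\psi\in C_c^\infty(\R^3)$, and let $\bar u=(z-\zeta_2)/(\zeta_1-\zeta_2)$ be the relative height, which is the auxiliary function of \cite{jlx}. The form $A=\eta^2\psi(\eta y)\,d\bar u$ has zero pullback to both faces. So $dA\in\mathcal E(M)$, as in the proof of Lemma \ref{lem_exact}. Since $d\bar u=\mathsf w\,dz+o(1)$ on the support of $A$,
\[
2\langle\mathcal R'',dA\rangle-\|dA\|^2=\eta^3\Big(2\int f'\cdot\nabla\psi-\int\mathsf w|\nabla\psi|^2+o(1)\Big).
\]

For the upper bound, let $A$ be smooth with compact support in $M$, and let $\ell$ be large. For $|Y|<\ell$ put $\psi(Y)=\eta^{-2}\int A_z(Y/\eta,z)\,dz$, integrating across the gap. Then the integral of $(dA)^\perp$ across the gap is $\eta^3\nabla\psi$. The Cauchy--Schwarz inequality gives, uniformly in $A$,
\[
\langle\mathcal R'',dA\rangle=\eta^3\int f'\cdot\nabla\psi,\qquad \|dA\|^2\ge(1-o(1))\,\eta^3\int_{|Y|<\ell}\mathsf w|\nabla\psi|^2 .
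\]
So $\limsup\eta^{-3}\mathcal N$ is at most the maximum of the functional in \eqref{limN} over $H^1(\{|Y|<\ell\})$. These maximizers have bounded energy. As $\ell\to\infty$, a subsequence converges locally weakly, modulo constants, to an element of $\mathcal X$. Lower semicontinuity proves \eqref{limN}.

\medskip
\noindent{\bf STEP 3.} The dipole field. Put $\phi=\psi_*+\phi_a\circ\mu^{-1}$. The Euler--Lagrange equation of $\psi_*$, together with \eqref{f}, \eqref{conf} and $D\mu(0)=I$, gives
\begin{equation}\label{dipole}
-\dv(\mathsf w\nabla\phi)=-e\cdot\nabla\boldsymbol\delta\qquad\text{in }\R^3 .
\end{equation}
We solve this equation a second time with the heat kernel. The kernel for the weight $\mathsf w$ is
\[
\mathcal K_t(Y,\widehat Y)=w(\xi)\,(4\pi t)^{-1/2}e^{-(Y_0-\widehat Y_0)^2/4t}\,k_t(\xi+Y',\xi+\widehat Y').
\]
Let $\phi_t=e\cdot\nabla_{\widehat Y}\mathcal K_t(\cdot,0)$ and $d_e(t)=e\cdot\nabla\phi_t(0)$. By \eqref{large}, in the weighted norm,
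\[
\|\phi_t\|^2=d_e(2t)\le Ct^{-3/2},\qquad \|\nabla\phi_t\|\le Ct^{-5/4}\qquad(t\ge1).
\]
So $\int_1^\infty(\phi_t-\phi_t(0))\,dt$ converges in $\mathcal X$ and, by interior estimates, locally with all derivatives.

For $t\le1$, \eqref{FK} shows that $\mathcal K_t$ is $t^{-3/2}e^{-|Y-\widehat Y|^2/4t}$ times a smooth function. Expand this function in $t$ with remainder $O(t^3)$, and use
\[
\int_0^1t^{j-3/2}e^{-r^2/4t}\,dt=\Gamma(\tfrac12-j)\Big(\frac r2\Big)^{2j-1}+\sum_{n\ge0}\frac{(-r^2/4)^n}{n!}\,\fp\int_0^1t^{j-n-3/2}\,dt .
\]
It follows that $\int_0^1\mathcal K_t\,dt$ is a smooth function divided by $|Y-\widehat Y|$, plus a $C^3$ function. The derivatives of the latter on the diagonal are the finite parts of the integrals of the derivatives of $\mathcal K_t$.

The function $\int_0^1\phi_t\,dt+\int_1^\infty(\phi_t-\phi_t(0))\,dt$ solves \eqref{dipole} and has finite energy away from the origin. Its difference with $\phi$ solves the homogeneous equation. Hence the difference is smooth and belongs to $\mathcal X$, and by density it is constant. We conclude that near the origin
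\begin{equation}\label{hadamard}
\phi\circ\mu=\phi_s+u,\qquad \phi_s=\frac{\text{smooth}}{|Y|^3},\qquad u\in C^2,\qquad e\cdot\nabla u(0)=\fp\int_0^\infty d_e(t)\,dt .
\end{equation}
Here we used that composition with $\mu$ preserves the form of $\phi_s$ and the value of $\nabla u(0)$. Adding a constant to $\psi_*$, we may assume $u(0)=0$. The difference $\phi_s-\phi_0$ has finite energy near the origin, so its numerator vanishes to third order. Thus $\phi_s-\phi_0=O(1)$ and $\nabla(\phi_s-\phi_0)=O(|Y|^{-1})$.

\medskip
\noindent{\bf STEP 4.} Conclusion. We have
\[
|\nabla\psi_*|^2-|\nabla(\phi_a\circ\mu^{-1})|^2=\nabla\phi\cdot\nabla(\phi-2\phi_a\circ\mu^{-1}).
\]
Integrate this with the weight $\mathsf w$ outside $\mu(\{|Y|\le\rho\})$, and integrate by parts. There is no term at infinity, by density and because \eqref{dipole} gives $\phi$ zero flux. With \eqref{limI}, \eqref{limN} and \eqref{conf} we obtain
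\[
\lim\eta^{-3}\Big(\mathcal N-\int_\Pi\mathcal I\Big)=-\fp\int_{|Y|=\rho}\widetilde{\mathsf w}\,\partial_\rho(\phi_s+u)\,(\phi_s-2\phi_0+u)\,dS .
\]
The product $\widetilde{\mathsf w}\,\partial_\rho\phi_s\,(\phi_s-2\phi_0)$ is a smooth function divided by $|Y|^7$. Its integral expands in odd powers of $\rho$ and has no constant term. With $\omega=Y/\rho$, the rest of the integrand is
\[\partial_\rho\phi_0\;Y\cdot\nabla u(0)-\phi_0\;\omega\cdot\nabla u(0)+O(\rho^{-1})=-\frac{3\,(e\cdot\omega)(\omega\cdot\nabla u(0))}{4\pi\rho^2}+O(\rho^{-1}).
\]
So the limit equals $e\cdot\nabla u(0)=\fp\int_0^\infty d_e(t)\,dt$.

We now sum over an orthonormal basis of vectors $e$. By \eqref{ward}, at the point $\xi$,
\[
\sum_ed_e(t)=\frac{w}{\sqrt{4\pi t}}\Big(\nabla\!\cdot\!\nabla'k_t+\frac{k_t}{2t}\Big)=-\frac{w\,L(E_t/w)}{2\sqrt{4\pi t}}-\partial_t\frac{E_t}{\sqrt{4\pi t}} .
\]
The function $t^{-1/2}E_t$ vanishes at infinity and expands in half-integer powers at $t=0$. So the last term has finite part integral zero. Also $\fp\int_0^\infty t^{-3/2}dt=0$. Hence $\sum_e\fp\int_0^\infty d_e=-\frac12w\mathcal D$, and \eqref{Tzzexact} gives
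\[
e_3\cdot T\nu-p=\delta^{-4}\eta^3\big(\tfrac14w\mathcal D+o(1)\big).
\]
Since $\eps^{5/2}\delta^{-4}\eta^3=\eps/\delta\to w(\xi)$, the proposition is proved.\qed

\subsection{Proof of Lemma \ref{lem_int}}

\noindent{\bf STEP 1.} Positivity and a formula for $\Theta'$. Let $I_t(\xi)=t\int_0^1V(\xi+\sqrt t\,W_s)\,ds$. Since $\nabla V\in L^1$, the function $\mathbb EI_t-tV$ is integrable with integral zero. By \eqref{FK},
\begin{equation}\label{loop}
\Theta(t)=\frac1{4\pi t}\int_{\R^2}\mathbb E\big(e^{-I_t}-1+I_t\big)\,d\xi .
\end{equation}
Loop representations of this kind are used for scalar Casimir energies in \cite{glm}. Since $V\in L^2\cap L^\infty$ and $V\not\equiv0$, we see that $0<\Theta(t)<\infty$, and that $\Theta(t)\le Ct$ for $t\le1$.

Replace $H$ by $s+\frac12\xi\cdot S\xi$. Then $V$ becomes $V_s=s^{-1}V(\xi/\sqrt s)$, and $\Theta(t)$ becomes $\Theta(t/s)$. At $s=1$ we have $\partial_s\log w=-w$. From $V=\frac12\Delta\log w+\frac14|\nabla\log w|^2$ we get
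\[
\partial_sV_s\big|_{s=1}=\tfrac12Lw=O\big((1+|\xi|)^{-4}\big).
\]
Differentiate \eqref{loop} at $s=1$. The measure on loops $\xi+\sqrt t\,W$ is invariant under cyclic shifts of the parameter. Therefore
\begin{equation}\label{Thetaprime}
\Theta'(t)=\frac12\int_{\R^2}(Lw)\,\widetilde E_t\,d\xi .
\end{equation}

\noindent{\bf STEP 2.} Integration by parts. Let $\chi_n(\xi)=\chi_1(\xi/n)$, $n\ge1$, where $\chi_1$ is a cutoff equal to $1$ on the unit disc and supported in the disc of radius $2$. Put
\[
j_n(t)=\int w^2\chi_n\,L(\widetilde E_t/w)\,d\xi=\int L(w\chi_n)\,\widetilde E_t\,d\xi .
\]
We have $|L(w\chi_n)|\le C(1+|\xi|)^{-4}$ uniformly in $n$, and $\widetilde E_t$ is bounded uniformly in $t$. So $|j_n|\le C$, and $j_n(t)\to2\Theta'(t)$ by \eqref{Thetaprime}.

Let $t\ge2$. If $n\le t$, then \eqref{Lbound} gives $|j_n(t)|\le Ct^{-1}\int_{|\xi|\le2t}w\le Ct^{-1}\log t$. If $n>t$, then $\chi_n-\chi_t$ vanishes for $|\xi|<t$, so $|j_n(t)-j_t(t)|\le Ct^{-2}$. Hence $|j_n(t)|\le Ct^{-1}\log t$ for all $n$. It follows that $\Theta(t)\le C\log^2t$, and so $0<\Lambda(S)<\infty$.

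Finally, $w^2\mathcal D$ is integrable by \eqref{dom} and Proposition \ref{prop_limit}. By Fubini's theorem and dominated convergence,
\[
\frac14\int w^2\mathcal D\,d\xi=\lim_{n\to\infty}\frac14\int_0^\infty\frac{j_n(t)}{\sqrt{4\pi t}}\,dt=\frac1{4\sqrt\pi}\int_0^\infty\frac{\Theta'(t)}{\sqrt t}\,dt=\frac1{8\sqrt\pi}\int_0^\infty\frac{\Theta(t)}{t^{3/2}}\,dt .
\]
This proves Lemma \ref{lem_int}.\qed

\end{document}
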